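\documentclass[12pt]{article}
\usepackage[letterpaper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}

\title{\bf A Boundary Jacobi Inequality Approach to Bernstein Problems for Curvature Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\hrulefill

\begin{abstract}
We classify entire admissible graphs with $\sigma_k(\kappa)=0$, for every $k$ and in every dimension. In Minkowski space each such spacelike graph is a cylinder over a convex hypersurface of dimension $k-1$. In Euclidean space the same holds if the graph has a linear upper bound. This extends the theorems of Cheng-Yau, Moser and Bombieri-De Giorgi-Miranda from the mean curvature to all higher order mean curvatures. In particular, every entire spacelike hypersurface of zero scalar curvature is flat. The method also shows that Lipschitz viscosity solutions of Hessian, curvature and conformal equations with bounded right hand side have a convex tangent cone at every point.
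\end{abstract}

\section{Introduction}

Let $M$ be the graph of a function $u$ of $n\ge2$ variables, either in Euclidean space $\R^{n+1}$ or, when $|Du|<1$, in Minkowski space $\R^{n,1}$. Write $\kappa=(\kappa_1,\dots,\kappa_n)$ for its principal curvatures, signed so that they are nonnegative for convex $u$. The prescribed curvature equation $\sigma_k(\kappa)=f$ is elliptic on the cone $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. Our subject is the homogeneous equation
\begin{equation}\label{eq:k}
\sigma_k(\kappa)=0,\qquad \kappa\in\overline{\Gamma}_k ,
\end{equation}
which arises from blowing up the general one.

For $k=1$ its entire solutions are well understood. In Minkowski space they are affine, by Calabi \cite{Cal} for $n\le4$ and by Cheng-Yau \cite{CY} for all $n$. In Euclidean space this fails for $n\ge8$ \cite{BDG}. It remains true in all dimensions if the gradient is bounded, by Moser \cite{Mos}, or if $u$ has a one-sided linear bound, by Bombieri-De Giorgi-Miranda \cite{BDM}. For $k\ge2$ there are many more solutions: a convex function of $k-1$ variables plus a linear function solves \eqref{eq:k}. The Bernstein problem therefore takes the following form.
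\begin{itemize}
\item[\textbf{I}] Is every entire spacelike solution of \eqref{eq:k} in $\R^{n,1}$ a convex cylinder of this kind?
\item[\textbf{II}] Is the same true in $\R^{n+1}$, in all dimensions, for solutions of linear growth?
\end{itemize}

Surfaces of zero Gauss curvature in $\R^3$ are covered by Hartman-Nirenberg \cite{HN}. For $k=n$ the solutions are convex by assumption; see Dinew-Guo-Jiao \cite{DGJ} for recent results in both spaces. Interior gradient estimates go back to Korevaar \cite{Kor}. They lead to Liouville theorems for solutions of sublinear growth, as in Wang \cite{Wang} and Chou-Wang \cite{CW}; Dinew-Ko\l odziej \cite{DK} treat bounded solutions of complex Hessian equations. Scalar-flat hypersurfaces have been studied through stability by Alencar-do Carmo-Elbert \cite{ACE}. Silva Neto \cite{SN} excluded entire scalar-flat graphs in $\R^4$ with $-\sigma_3\ge c\,\sigma_1^3>0$, and Zhou \cite{Zhou} recently proved gap theorems for the total mean curvature. We know of no earlier answer to Question \textbf{I} or \textbf{II} for $2\le k\le n-1$.

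There is a related local question. For $k=2$ and positive right hand side, interior second order estimates are now known \cite{LW,QY}. For the Hessian equation the right hand side may be H\"older or Dini continuous \cite{CZZ,HLT}, and $C^{1,\alpha}$ estimates hold when it only lies between positive constants \cite{He,Lyu}. For $k\ge3$ there are singular solutions \cite{Urb}. Solutions of the $\sigma_k$-Loewner-Nirenberg problem are locally Lipschitz \cite{GLN}, but need not be differentiable, even for $k=2$ \cite{LN,LNX}. So we also ask:
\begin{itemize}
\item[\textbf{III}] What first order regularity do solutions have for general $k$, if the right hand side is merely bounded?
\end{itemize}

We answer these questions for a general open convex symmetric cone $\Gamma$ with $\Gamma_n\subset\Gamma\subset\Gamma_1$. A symmetric matrix is said to lie in $\Gamma$ if its eigenvalues do. Let $m=m(\Gamma)$ be the least integer such that the vector $(1,\dots,1,0,\dots,0)$ with $m$ ones lies in $\Gamma$. Then $m(\Gamma_k)=k$, and \eqref{eq:k} reads $\kappa\in\partial\Gamma_k$. We call $u$ an \emph{$m$-cylinder} if, after a rotation of $\R^n$,
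\[
u(x)=p\cdot x+g(x_1,\dots,x_{m-1})\qquad\text{with $g$ convex.}
\]
Every $C^2$ $m$-cylinder satisfies $\kappa\in\partial\Gamma$. Our two main theorems give the converse.

\begin{theorem}\label{thm:E}
Let $u\in C^3(\R^n)$ have a graph in $\R^{n+1}$ with $\kappa\in\partial\Gamma$ everywhere. If $\liminf_{R\to\infty}R^{-1}\sup_{B_R}u<\infty$, then $u$ is an $m$-cylinder with bounded gradient.
\end{theorem}

\begin{theorem}\label{thm:M}
Let $u\in C^3(\R^n)$, $|Du|<1$, have a graph in $\R^{n,1}$ with $\kappa\in\partial\Gamma$ everywhere. Then $u$ is an $m$-cylinder.
\end{theorem}

Theorem \ref{thm:M} has no growth or curvature hypothesis. We do not address the Euclidean problem without a growth condition. For the scalar curvature, admissibility can be dropped.

\begin{corollary}\label{cor:scal}
Let $u\in C^\infty(\R^n)$ have a graph of zero scalar curvature. Assume that the graph is spacelike in $\R^{n,1}$, or that it lies in $\R^{n+1}$ and $Du$ is bounded. Then $u(x)=p\cdot x+g(e\cdot x)$ for some $p,e\in\R^n$ and some function $g$ of one variable. In particular the graph is flat.
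\end{corollary}

For Question \textbf{III}, put $\G(B)=\sup\{t:B-tI\in\Gamma\}$. This function is monotone, satisfies $\G(B+tI)=\G(B)+t$, and vanishes exactly on $\partial\Gamma$. Given invertible matrices $S(x,p)$, consider the inequality
\begin{equation}\label{eq:visc}
\big|\G\big(S^T\,D^2u\;S\big)\big|\le\Lambda,\qquad S=S(x,Du).
\end{equation}
It is understood in the viscosity sense: $\G\ge-\Lambda$ for test functions touching from above, and $\G\le\Lambda$ for those touching from below.

\begin{theorem}\label{thm:T}
Let $S$ be locally Lipschitz, and let $u$ be a Lipschitz solution of \eqref{eq:visc} in an open set of $\R^n$. For every $x$ there is a compact convex set $\Sigma(x)$ of dimension at most $m-1$ such that
\[
u(x+z)=u(x)+\max_{p\in\Sigma(x)}p\cdot z+o(|z|).
\]
The set $\{x:\dim\Sigma(x)\ge j\}$ is covered by countably many Lipschitz graphs of dimension $n-j$. In particular $u$ is differentiable outside countably many Lipschitz hypersurfaces, and $Du$ is continuous on the set where it exists.
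\end{theorem}

Since $\G\le\sigma_k^{1/k}$ on $\Gamma=\Gamma_k$, Theorem \ref{thm:T} applies to Lipschitz admissible viscosity solutions of $\sigma_k(D^2u)=f$ and of $\sigma_k(\kappa)=f$ with $f\ge0$ bounded. It also applies, locally, to the Loewner-Nirenberg equation
\[
\sigma_k\big(D^2u-Du\otimes Du+\tfrac12|Du|^2I\big)=c\,e^{2ku}.
\]
The solutions on annuli in \cite{LN} show that the dimension $n-1$ is optimal for this equation.

The classical proofs for $k=1$ use the Harnack inequality or the Simons identity. For $k\ge2$ the linearized operator may degenerate or vanish, and the cylinders show that neither a Harnack inequality for $Du$ nor a curvature estimate can hold.

Our estimates resemble the boundary Jacobi inequality of Chen-Jian-Zhou \cite{CJZ}. They multiply a quantity satisfying a Jacobi inequality by a cut-off function supported in a thin region. The gradient term of the inequality then absorbs the cut-off, despite the degeneracy of the operator. They apply this to the mean curvature, and use $f>0$ to bound the ellipticity from below before integrating by parts. We have $f=0$, and we work pointwise with first order quantities instead. At a maximum point the gradient of the cut-off has a definite component along directions of negative curvature, and there the operator is uniformly elliptic. For the vertical direction this observation is Korevaar's \cite{Kor}.

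The new point is that the estimate holds in every direction in which $M$ is monotone. It forces the tangent cone of $u$ to be the support function of the convex hull of its gradient image. A saddle-shaped quadratic, like the one used to cut the graph in \cite{Moo,CJZ}, then bounds the dimension of that hull. The idea of enlarging a cone of monotonicity comes from Caffarelli \cite{Caf}. For viscosity solutions we use a two-point version of the inequality, in the manner of Ishii-Lions \cite{IL}, together with comparison with cones as in \cite{CEG}. Other multi-point arguments for Hessian equations can be found in \cite{HLT}.

Section 2 contains the estimates for smooth graphs and the proof of Theorem \ref{thm:E}. Section 3 contains the two-point estimate and the proofs of the remaining results.

\section{Boundary Jacobi inequalities}

For a compact convex set $\Sigma\subset\R^n$ we write $h_\Sigma(z)=\max_{p\in\Sigma}p\cdot z$. We identify symmetric matrices with bilinear forms, write $B(\xi)=B(\xi,\xi)$, and put $F\cdot B=\operatorname{tr}(FB)$. Since $\Gamma$ is open, we can fix $c_0\in(0,1)$ with
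\begin{equation}\label{eq:c0}
(\underbrace{1,\dots,1}_{m},0,\dots,0)-c_0(1,\dots,1)\in\Gamma .
\end{equation}
We set $c_1=c_0/m$.

\begin{lemma}\label{lem:cone}
\textup{(a)} If $\lambda\in\overline\Gamma$ has a negative entry, then it has at least $m$ positive entries.

\textup{(b)} Let $B=\operatorname{diag}(\lambda_1,\dots,\lambda_n)\in\partial\Gamma$. There is a diagonal matrix $F\ge0$ with $\operatorname{tr}F=1$ and $F\cdot B=0$, such that $F\cdot B'\ge\G(B')$ for every symmetric $B'$, and
\begin{equation}\label{eq:neg}
F^{ii}\ge c_1\quad\text{whenever }\lambda_i<0 .
\end{equation}
\end{lemma}

\begin{proof}
(a) Otherwise we may assume that the last $n-m+1$ entries are nonpositive with negative sum. Averaging over their permutations makes all of them negative. Adding a vector with positive entries then gives a point $(T,\dots,T,0,\dots,0)\in\Gamma$ with $m-1$ entries equal to $T>0$. This contradicts the definition of $m$.

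(b) Let $(F^{11},\dots,F^{nn})$ be a supporting functional of $\Gamma$ at $\lambda$. Its entries are nonnegative, and we normalize their sum to be $1$. The diagonal of a symmetric matrix is a convex combination of permutations of its eigenvalues. Hence $F\cdot B'\ge0$ for $B'\in\overline\Gamma$, which gives $F\cdot B'\ge\G(B')$ in general. Exchanging two entries of $\lambda$ shows that $\lambda_i<\lambda_j$ implies $F^{ii}\ge F^{jj}$. If $\lambda_i<0$, then (a) provides $m$ indices $j$ with $\lambda_j>0$. By \eqref{eq:c0} the corresponding $F^{jj}$ have sum at least $c_0$. This proves \eqref{eq:neg}.
\end{proof}

Let $X$ be the position vector of $M$, $\nu$ the upward unit normal and $e_1,\dots,e_n$ an orthonormal tangent frame. Subscripts denote covariant derivatives. The structure equations are
\[
X_{ij}=h_{ij}\nu,\qquad \nu_i=\mp h_{ij}e_j,\qquad h_{ijk}=h_{ikj},
\]
with the upper sign in $\R^{n+1}$ and the lower sign in $\R^{n,1}$. Up to a positive factor, $\kappa$ is the vector of eigenvalues of $S\,D^2u\,S$, where $S=S(Du)$ and
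\begin{equation}\label{eq:S}
S(p)=(I\pm p\otimes p)^{-1/2}.
\end{equation}

Suppose that $\kappa\in\partial\Gamma$ on $M$. At a given point we diagonalize $h_{ij}$, take $F$ from Lemma \ref{lem:cone}(b), and put
\[
\Delta_F\phi=F^{ij}\phi_{ij},\qquad |\nabla_F\phi|^2=F^{ij}\phi_i\phi_j,\qquad V=\sum_iF^{ii}\kappa_i^2 .
\]
Extend the frame by parallel transport and keep the numbers $F^{ij}$ fixed. Then $F^{ij}h_{ij}\ge0$ nearby, with equality at the point. So at that point
\begin{equation}\label{eq:diff}
F^{ij}h_{ij}=0,\qquad F^{ij}h_{ijk}=0 .
\end{equation}
We will use third derivatives only at points with a negative principal curvature. Theorems \ref{thm:E} and \ref{thm:M} therefore hold for $C^2$ functions that are $C^3$ on the open set $\{D^2u\ne0\}$.

\begin{lemma}[Boundary Jacobi inequality]\label{lem:BJ}
Let $M\subset\R^{n+1}$ satisfy $\kappa\in\partial\Gamma$, and let $\omega$ be a constant vector with $\phi=\langle\nu,\omega\rangle>0$. For a $C^2$ function $\chi\ge0$, the quotient $Q=\chi/\phi$ satisfies
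\[
\Delta_FQ+2F^{ij}Q_i(\log\phi)_j\ \ge\ \phi^{-1}\Delta_F\chi .
\]
\end{lemma}

\begin{proof}
With $\omega_j=\langle\omega,e_j\rangle$ we have $\phi_i=-h_{ij}\omega_j$ and $\phi_{ij}=-h_{ijk}\omega_k-h_{ik}h_{kj}\phi$. By \eqref{eq:diff}, $\Delta_F\phi=-V\phi\le0$. Equivalently, $1/\phi$ satisfies the Jacobi inequality $\Delta_F(1/\phi)\ge2\phi\,|\nabla_F(1/\phi)|^2$. Expanding $\Delta_F(Q\phi)$ gives the claim.
\end{proof}

\subsection{Korevaar-type gradient estimates}

\begin{prop}\label{prop:Kor}
Let $M\subset\R^{n+1}$ be an entire graph with $\kappa\in\partial\Gamma$. Let $\omega$ be a unit vector with $\phi=\langle\nu,\omega\rangle>0$ on $M$. Suppose that $X_0\in M$, $R>0$, $0<\delta<1$, and that $M$ does not meet the open ball of radius $\delta R$ about $X_0+R\omega$. Then $\phi(X_0)\ge c(\Gamma,\delta)>0$.
\end{prop}

\begin{proof}
We may take $X_0=0$ and $R=1$. Put
\[
t=\langle X,\omega\rangle,\qquad \zeta=1+t-\frac{2|X-t\omega|^2}{\delta^2},\qquad \chi=e^{\mu\zeta}-1,\qquad \mu=\frac{32}{c_1\delta^2}.
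\]
The set $\{X\in M:t\le1,\ \zeta\ge0\}$ is compact. On it the ambient derivatives of $\zeta$ satisfy
\[
\langle D\zeta,\omega\rangle=1,\qquad |D\zeta|\le5/\delta,\qquad D^2\zeta\ge-4\delta^{-2}I .
\]
The function $Q=\chi/\phi$ is positive at $0$, so it has a positive maximum on this set. The maximum point has $\zeta>0$. It also has $t<1$, since otherwise it would lie in the excluded ball. We compute at this point.

Suppose that $\phi\le\delta/10$ there. Then
\[
\sum_i\omega_i\zeta_i=1-\phi\langle D\zeta,\nu\rangle\ge\tfrac12 .
\]
The equation $\nabla Q=0$ says that $-\kappa_i\omega_i=\lambda\zeta_i$ for some $\lambda>0$. So $\omega_i\zeta_i\le0$ whenever $\kappa_i\ge0$. It follows that $\sum_{\kappa_i<0}\omega_i\zeta_i\ge\frac12$, and hence $\sum_{\kappa_i<0}\zeta_i^2\ge\frac14$. By \eqref{eq:neg}, $|\nabla_F\zeta|^2\ge c_1/4$. By \eqref{eq:diff}, $\Delta_F\zeta\ge-4/\delta^2$. Therefore
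\[
\Delta_F\chi\ge\mu e^{\mu\zeta}\Big(\frac{\mu c_1}4-\frac4{\delta^2}\Big)>0 ,
\]
which contradicts Lemma \ref{lem:BJ} at a maximum of $Q$.

Thus $\phi>\delta/10$ at the maximum point. As $\zeta\le2$, we obtain $(e^\mu-1)/\phi(0)\le10e^{2\mu}/\delta$.
\end{proof}

\subsection{Cheng-Yau-type estimates}

In Minkowski space we cut off with the Lorentz distance, as in \cite{CY}. Only a one-sided estimate can be expected.

\begin{prop}\label{prop:CY}
Let $u$ be as in Theorem \ref{thm:M}. Then for all $x,y\in\R^n$,
\begin{equation}\label{eq:CY}
u(y)\ge u(x)+Du(x)\cdot(y-x)-C(\Gamma)\sqrt{1-|Du(x)|^2}\;|y-x| .
\end{equation}
\end{prop}

\begin{proof}
Translate so that $y=0$ and $u(0)=0$. Put
\[
z=\langle X,X\rangle=|x|^2-u^2,\qquad \psi=-\langle X,\nu\rangle=\frac{u-x\cdot Du}{\sqrt{1-|Du|^2}},\qquad \xi_i=\langle X,e_i\rangle .
\]
Since $z\le|x|^2$, it suffices to prove $\psi\le C\sqrt z$. We have $z>0$ for $x\ne0$. If $\theta=\max_{|x|=1}|u|<1$, then $z\ge(1-\theta)|x|$ for $|x|\ge1$, so $z$ is proper. The structure equations and \eqref{eq:diff} give
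\[
z_i=2\xi_i,\qquad |\xi|^2=z+\psi^2,\qquad \psi_i=-\kappa_i\xi_i,\qquad \Delta_Fz=2,\qquad \Delta_F\psi=V\psi .
\]

Let $\chi=R^2-z$ and $\beta=2/c_1$. Suppose that $Q=\psi\chi^\beta$ has a positive maximum on $\{z\le R^2\}$. At that point $\xi\ne0$, and $\nabla Q=0$ says that
\[
\kappa_i=-\alpha\quad\text{whenever }\xi_i\neq0,\qquad\text{where }\alpha=2\beta\psi/\chi>0 .
\]
Put $a=F(\xi)/|\xi|^2$. Then $a\ge c_1$ by \eqref{eq:neg}, and the $F^{ii}$ with $\kappa_i=-\alpha$ have sum at least $a$. Since $\sum F^{ii}\kappa_i=0$, we get $\sum_{\kappa_i>0}F^{ii}\kappa_i\ge\alpha a$. The Cauchy-Schwarz inequality and $\operatorname{tr}F=1$ now give
\[
V\ge\alpha^2a+\alpha^2a^2\ge(1+c_1)\alpha^2a .
\]
The surplus $c_1$ absorbs the cut-off. Indeed
\[
0\ge\Delta_F\log Q=V-\frac{4(\beta^2+\beta)\,a\,|\xi|^2}{\chi^2}-\frac{2\beta}\chi ,
\]
and multiplying by $\chi^2/(4\beta^2a)$ yields
\[
(1+c_1)\psi^2\le\Big(1+\frac{c_1}2\Big)(z+\psi^2)+\frac\chi4 .
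\]
Hence $\psi\le2R/\sqrt{c_1}$ at the maximum point, and $Q\le CR^{2\beta+1}$ on $\{z\le R^2\}$. At a given point $X\ne0$ we choose $R^2=2z(X)$ and find $\psi\le C\sqrt z$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:E}}

We first show how to cut a tangent cone whose dimension is too large.

\begin{lemma}\label{lem:cut}
Let continuous functions $u_j$ converge to $h_\Sigma$ uniformly near $0$. Suppose that $\dim\Sigma\ge m$. Let $p_0$ be in the relative interior of $\Sigma$, and let $K\ge1$. Then there are a quadratic polynomial $w$ and points $x_j\to0$ such that $u_j-w$ has a local minimum at $x_j$ for large $j$, $Dw(x_j)\to p_0$, and
\[
\G(S^TD^2w\,S)\ge c_0K^{-2}\qquad\text{whenever }\|S\|,\|S^{-1}\|\le K .
\]
\end{lemma}

\begin{proof}
Choose orthogonal coordinates $x=(x',x'')$, $x'\in\R^m$, and $\epsilon>0$ such that $h_\Sigma(x)\ge p_0\cdot x+\epsilon|x'|$. Put
\[
w=p_0\cdot x+|x'|^2-\tfrac12c_0K^{-4}|x''|^2 .
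\]
Then $h_\Sigma-w$ has a strict local minimum at $0$, which gives the points $x_j$. By the minimax principle, $S^TD^2w\,S$ has $m$ eigenvalues that are at least $2K^{-2}$, and none below $-c_0K^{-2}$. The claim follows from \eqref{eq:c0}.
\end{proof}

\begin{lemma}\label{lem:split}
Let $u\in C^2(\R^n)$ be Lipschitz, with graph in $\R^{n+1}$ or spacelike in $\R^{n,1}$, and with $\kappa\in\partial\Gamma$. Let $\Sigma$ be the closed convex hull of $Du(\R^n)$. If $u(Re)/R\to h_\Sigma(e)$ as $R\to\infty$ for every unit vector $e$, then $u$ is an $m$-cylinder.
\end{lemma}

\begin{proof}
The functions $u_j(x)=u(jx)/j$ solve the same equation and converge locally uniformly to $h_\Sigma$. Suppose that $\dim\Sigma\ge m$, and let $p_0$ be a relative interior point. In the spacelike case $|p_0|<1$, because the unit ball is strictly convex. So the matrix \eqref{eq:S} and its inverse are bounded near $p_0$, say by $K$. At the points $x_j$ of Lemma \ref{lem:cut} we have $Du_j=Dw$ and $D^2u_j\ge D^2w$. This puts the curvatures of $u_j$ in the open cone $\Gamma$, a contradiction.

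Hence $\dim\Sigma\le m-1$, and after a rotation $u=p\cdot x+g(x_1,\dots,x_{m-1})$. At most $m-1$ principal curvatures are nonzero. By Lemma \ref{lem:cone}(a) none is negative, so $g$ is convex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
Choose $A\ge1$ and $R_j\to\infty$ with $u\le AR_j$ on $B_{R_j}$. Let $\omega$ be the upward vertical unit vector. For any $X_0\in M$ and large $j$, the ball of radius $R_j/2$ about $X_0+3AR_j\omega$ lies above $M$. Proposition \ref{prop:Kor}, with $\delta=1/(6A)$, bounds $\langle\nu,\omega\rangle=(1+|Du|^2)^{-1/2}$ from below uniformly on $M$. Thus $u$ is Lipschitz.

Let $\Sigma$ be the closed convex hull of $Du(\R^n)$, and let $e$ be a unit vector. Put $L=h_\Sigma(e)=\sup u_e$, so that $\limsup u(Re)/R\le L$. Suppose that $u(R_je)\le(L-\theta)R_j$ for some $\theta>0$ and some sequence $R_j\to\infty$. For $0<\epsilon<1$ let $Y=(e,L+\epsilon)\in\R^{n+1}$. Then
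\[
\langle\nu,Y\rangle=\frac{L+\epsilon-u_e}{\sqrt{1+|Du|^2}}>0 .
\]
For any $X_0\in M$ and large $j$, the point $X_0+R_jY$ lies at height at least $\theta R_j/2$ above $M$. Its distance from $M$ is therefore at least $c\theta R_j$, where $c$ depends only on the Lipschitz constant of $u$. Proposition \ref{prop:Kor}, with $\omega=Y/|Y|$, gives $L+\epsilon-u_e\ge c'$ on $\R^n$. Here $c'>0$ does not depend on $\epsilon$. For $\epsilon<c'$ this contradicts the definition of $L$.

So $u(Re)/R\to h_\Sigma(e)$, and Lemma \ref{lem:split} completes the proof.
\end{proof}

\section{Estimates for Hessian-type equations}

In this section $u$ need not be differentiable, and we replace the gradient by difference quotients. The following matrix inequality takes the place of the Jacobi inequality.

\begin{lemma}\label{lem:mat}
Let $A,B$ be symmetric matrices, $e$ a unit vector, $w\in\R^n$ and $\beta>0$. Suppose that $\G(A)\ge-\beta/4$ and
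\[
B(\xi)\ge A(\xi+\sigma e)+\beta(\sigma+w\cdot\xi)^2\qquad\text{for all }\xi\in\R^n,\ \sigma\in\R .
\]
Then $\G(B)\ge\G(A)+c_1\beta/8$.
\end{lemma}

\begin{proof}
Taking $\xi=0$ gives $\alpha:=-A(e)\ge\beta$. With $d=-Ae$, the right hand side of the hypothesis is at least
\[
A(\xi)+\beta(w\cdot\xi)^2+2\sigma(\beta w-d)\cdot\xi-\alpha\sigma^2 .
\]
Maximizing in $\sigma$ and using $\beta\le\alpha$, we find
\[
B(\xi)\ge A(\xi)+\frac{(\beta w\cdot\xi)^2+((\beta w-d)\cdot\xi)^2}\alpha\ge Z(\xi),\qquad Z=A+\frac{d\otimes d}{2\alpha}.
\]
Note that $Ze=-d/2$ and $Z(e)=-\alpha/2$. Put $t=\G(Z)$, so that $t\ge\G(A)\ge-\alpha/4$.

Diagonalize $Z$, with eigenvalues $z_i$, and let $e^i$ be the components of $e$. Take $F$ from Lemma \ref{lem:cone}(b) at $Z-tI$. Let $J=\{i:z_i<\min(t,0)\}$. Then $F^{ii}\ge c_1$ for $i\in J$, and $z_i\ge-\alpha/4$ for $i\notin J$. Hence $\sum_J|z_i|(e^i)^2\ge\alpha/4$, and by the Cauchy-Schwarz inequality
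\[
F(d)=4F(Ze)\ge4c_1\sum_Jz_i^2(e^i)^2\ge\frac{c_1\alpha^2}4 .
\]
Therefore $\G(B)\ge t=F\cdot Z=F\cdot A+F(d)/(2\alpha)\ge\G(A)+c_1\alpha/8$.
\end{proof}

Until the end of Section 3.1 we work in the following setting. Let $K\ge1$ and $0<\delta\le\rho\le K$. Let $u$ be Lipschitz in $B_2$, with $Du$ in a compact convex set $\Sigma$. Let $q\in\R^n$ satisfy $|p-q|\le\rho$ for all $p\in\Sigma$, and put
\[
v=u-q\cdot x,\qquad \Sigma'=\{p\in\Sigma:|p-q|\ge\rho-\delta\}.
\]
We assume that $S$ is continuous for $p$ in a neighborhood of $\Sigma'$, and that \eqref{eq:visc} holds for test functions with gradient in that neighborhood. Finally, on $B_2\times\Sigma'$ we assume
\begin{equation}\label{eq:SK}
\|S\|,\|S^{-1}\|\le K,\qquad \|S(x,p)-S(y,p')\|\le K|p-p'|+\Lambda|x-y| .
\end{equation}
For a cut-off function $b(x,s)$ and $\epsilon>0$ we consider
\[
\Phi(x,y)=v(y)-v(x)-\rho s+\epsilon\,b(x,s),\qquad s=|y-x| .
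\]
Since $|Dv|\le\rho$, we have $\Phi\le0$ wherever $b\le0$.

\begin{lemma}[Two-point boundary Jacobi inequality]\label{lem:two}
There is $c_2=c_2(\Gamma,K)\in(0,1)$ with the following property. Given $N\ge1$, let $\epsilon\le\epsilon_0(\Gamma,K,\delta,N)$ and $\Lambda\le\epsilon^2$. Then $\Phi$ has no local maximum at a pair with $0<s\le1$ at which $b$ is $C^2$,
\[
|b_s|\le N,\qquad |D_xb|\le Ns,
\]
and, for some $\beta\ge1$ and $w\in\R^n$,
\begin{equation}\label{eq:b}
D^2b(\xi,\sigma)\ge\beta(\sigma+w\cdot\xi)^2-c_2\beta(|\xi|^2+\sigma^2)\qquad\text{for all }(\xi,\sigma)\in\R^n\times\R .
\end{equation}
Here $D^2b$ is the Hessian of $b$ in the variables $(x,s)$, viewed as a quadratic form.
\end{lemma}

\begin{proof}
Suppose that $(x,y)$ is such a maximum. Put $e=(y-x)/s$ and
\[
p_y=q+(\rho-\epsilon b_s)e,\qquad p_x=p_y+\epsilon D_xb .
\]
We use the theorem on sums \cite[Theorem 3.2]{CIL}. For each $\tau>0$ it gives a limiting superjet $(p_y,A)$ of $u$ at $y$ and a limiting subjet $(p_x,B)$ of $u$ at $x$ such that, for all $\xi,\eta\in\R^n$,
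\begin{equation}\label{eq:sums}
A(\eta)-B(\xi)\le(\rho-\epsilon b_s)\frac{|(\eta-\xi)^\perp|^2}s-\epsilon D^2b\big(\xi,e\cdot(\eta-\xi)\big)+\tau(|\xi|^2+|\eta|^2).
\end{equation}
Here $\perp$ denotes the component orthogonal to $e$. Gradients of jets of $u$ lie in $\Sigma$. So $p_x,p_y\in\Sigma'$ once $2\epsilon N\le\delta$.

Let $P=S(y,p_y)$, $Q=S(x,p_x)$, $A'=P^TAP$ and $B'=Q^TBQ$. By \eqref{eq:visc} and \eqref{eq:SK},
\[
\G(A')\ge-\Lambda,\qquad \G(B')\le\Lambda,\qquad \|P-Q\|\le(KN+1)\epsilon s .
\]
We take $\epsilon$ so small that $(KN+1)\epsilon\le1$. Choose a unit vector $e'$ with $Pe'=\ell e$, where $K^{-1}\le\ell\le K$. In \eqref{eq:sums} substitute $\xi=Q\xi'$ and $\eta=P(\xi'+\sigma e')$. Then
\[
\eta-\xi=(P-Q)\xi'+\ell\sigma e .
\]
So the first term on the right of \eqref{eq:sums} is at most $C(K,N)\epsilon^2|\xi'|^2$. Moreover $e\cdot(\eta-\xi)+w\cdot\xi=\ell(\sigma+w'\cdot\xi')$ for some vector $w'$. Using \eqref{eq:b} and $\sigma^2\le2|\xi'|^2+2|\xi'+\sigma e'|^2$, we obtain
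\[
(B'+\theta I)(\xi')\ge(A'-\theta I)(\xi'+\sigma e')+\beta'(\sigma+w'\cdot\xi')^2,
\]
where
\[
\beta'=\epsilon\beta/K^2,\qquad \theta=C(K)(c_2\epsilon\beta+\tau)+C(K,N)\epsilon^2 .
\]
Choose $c_2$, then $\epsilon_0$, then $\tau$, so small that $\Lambda+\theta\le c_1\beta'/32$. Lemma \ref{lem:mat} then applies to $A'-\theta I$ and $B'+\theta I$. It gives $2(\Lambda+\theta)\ge c_1\beta'/8$, a contradiction.
\end{proof}

\subsection{Sharp Lipschitz estimates}

The next result says that if $v$ does not attain its Lipschitz constant along unit chords issuing from the origin, then that constant drops near the origin.

\begin{prop}\label{prop:drop}
There is $\eta=\eta(\Gamma,K,\delta)>0$ such that, if $\Lambda\le\eta$ and
\[
v(y)-v(0)\le\rho-2\delta\qquad\text{for all }|y|=1,
\]
then $v$ has Lipschitz constant at most $\rho-\eta$ in $B_\eta$.
\end{prop}

\begin{proof}
Put $a=\delta/(4K)\le\frac14$ and $s_0=c_2a^2/4$. Since $|Dv|\le K$, the hypothesis gives
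\begin{equation}\label{eq:top}
v(y)-v(x)\le\rho-\delta\qquad\text{for }|x|\le2a,\ |y-x|=1 .
\end{equation}
We use two cut-off functions. The first carries \eqref{eq:top} from $s=1$ down to $s=s_0$, and the second carries it down to $s=0$.

Fix $x_0$ with $|x_0|\le a$. On the set $\{|x-x_0|\le a,\ s_0/2\le s\le1\}$ take
\[
b=e^{\mu\zeta}-1,\qquad \zeta=s-\frac{s_0}2-\frac{|x-x_0|^2}{a^2},\qquad \mu=\frac2{c_2a^2}.
\]
We have $b\le0$ where $|x-x_0|=a$ or $s=s_0/2$. By \eqref{eq:top}, $\Phi\le0$ where $s=1$, provided $\epsilon e^\mu\le\delta$. So a positive maximum of $\Phi$ would be interior and would have $\zeta>0$. There
\[
D^2b(\xi,\sigma)=\mu^2e^{\mu\zeta}(\sigma+D_x\zeta\cdot\xi)^2-\frac{2\mu}{a^2}e^{\mu\zeta}|\xi|^2,
\]
so \eqref{eq:b} holds with $\beta=\mu^2e^{\mu\zeta}$. The first order bounds hold with some $N(\Gamma,K,\delta)$, because $s\ge s_0/2$. Lemma \ref{lem:two} shows that $\Phi\le0$ for some $\epsilon=\epsilon_1(\Gamma,K,\delta)$, if $\Lambda\le\epsilon_1^2$. Evaluating at $x=x_0$ and $s=s_0$, we find $\delta_1=\delta_1(\Gamma,K,\delta)>0$ with
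\begin{equation}\label{eq:mid}
v(y)-v(x)\le(\rho-\delta_1)s_0\qquad\text{for }|x|\le a,\ |y-x|=s_0 .
\end{equation}

Next, on the set $\{|x|\le a,\ s\le s_0\}$ take
\[
b=s\Big(1+\frac s{s_0}-\frac{2|x|^2}{a^2}\Big).
\]
We have $b\le0$ where $s=0$ or $|x|=a$. By \eqref{eq:mid}, $\Phi\le0$ where $s=s_0$, provided $2\epsilon\le\delta_1$. Also $|b_s|\le3$, $|D_xb|\le4s/a$, and
\[
D^2b(\xi,\sigma)\ge\frac2{s_0}\sigma^2-\frac8{a^2}(|\xi|^2+\sigma^2).
\]
This is \eqref{eq:b} with $\beta=2/s_0$ and $w=0$. Lemma \ref{lem:two} shows that $\Phi\le0$ for some $\epsilon=\epsilon_2(\Gamma,K,\delta)$, if $\Lambda\le\epsilon_2^2$. Hence
\[
v(y)-v(x)\le(\rho-\epsilon_2/2)|y-x|\qquad\text{for }|x|\le a/2,\ |y-x|\le s_0 .
\]
The proposition follows.
\end{proof}

We will combine this with an elementary fact.

\begin{lemma}\label{lem:supp}
Let $U$ be continuous on the unit sphere, with $U\le h_\Sigma$. Suppose that
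\begin{equation}\label{eq:far}
\max_{|z|=1}\big(U(z)-q\cdot z\big)\ge\max_{p\in\Sigma}|p-q|\qquad\text{for every }q\in\R^n .
\end{equation}
Then $U=h_\Sigma$ on the sphere.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector and take $q=-Te$ with $T>0$. There is a unit vector $z_T$ with $U(z_T)+T\,e\cdot z_T\ge T+h_\Sigma(e)$. Thus $U(z_T)\ge h_\Sigma(e)$, and $z_T\to e$ as $T\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:M}}

\begin{proof}
Assume $u(0)=0$. Let $\Sigma\subset\overline{B}_1$ be the closed convex hull of $Du(\R^n)$. Let $U$ be a locally uniform limit of $u_j(x)=u(R_jx)/R_j$ with $R_j\to\infty$. Then $U\le h_\Sigma$. By Lemmas \ref{lem:supp} and \ref{lem:split} it suffices to verify \eqref{eq:far} for every such $U$. Fix $q$ and put $\rho=\max_\Sigma|p-q|$. We may assume $\rho>0$.

Suppose first that this maximum is attained at some $p$ with $|p|=1$. Then $p$ is an extreme point of $\Sigma$, so it is a limit of gradients of $u$. For fixed $x$, inequality \eqref{eq:CY} with $y=R_jz$ gives
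\[
U(z)\ge Du(x)\cdot z-C\sqrt{1-|Du(x)|^2}\,|z| .
\]
Letting $Du(x)\to p$, we get $U(z)\ge p\cdot z$. This implies \eqref{eq:far}.

In the remaining case $\Sigma'$ is a compact subset of the open unit ball for all small $\delta$. So the matrix \eqref{eq:S} satisfies \eqref{eq:SK} for some $K\geq\rho$, with $\Lambda=0$. If \eqref{eq:far} fails, we may also choose $\delta$ so small that $U(z)-q\cdot z\le\rho-3\delta$ for $|z|=1$. Proposition \ref{prop:drop} then applies to $u_j$ for large $j$. It gives $|Du-q|\le\rho-\eta$ in $B_{\eta R_j}$, with $\eta$ independent of $j$. So this bound holds on all of $\R^n$, which contradicts the definition of $\rho$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:scal}}

\begin{proof}
The scalar curvature is $\pm2\sigma_2(\kappa)$. So the mean curvature $H$ satisfies $H^2=\sum\kappa_i^2$, and $D^2u=0$ exactly where $H=0$. Let $\Omega$ be a component of $\{H\ne0\}$. After replacing $u$ by $-u$ if necessary, $\kappa\in\partial\Gamma_2$ on $\Omega$. We extend $u|_\Omega$ by affine functions, using Sacksteder's argument for flat points \cite{Sac}; see also \cite{HW}.

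Let $E$ be a component of $\R^n\setminus\Omega$. Then $\partial E\subset\partial\Omega$, and so $D^2u=0$ on $\partial E$. Both $E$ and its complement are connected. Since $\R^n$ is unicoherent, $\partial E$ is connected. Sard's theorem, applied to each partial derivative of $u$, shows that $Du$ is a constant $p$ on $\partial E$. Applied to $u-p\cdot x$, it shows that $u$ has the same tangent affine function $\ell_E$ at all points of $\partial E$. Define $\tilde u=u$ on $\Omega$ and $\tilde u=\ell_E$ on each $E$.

We check that $\tilde u\in C^2$. This is clear away from $\partial\Omega$. Let $x\in\partial\Omega$. If $y\notin\Omega$, the segment $[x,y]$ contains a boundary point $y'$ of the component containing $y$. Then $\tilde u(y)=u(y')+Du(y')\cdot(y-y')$. As $D^2u(x)=0$, it follows for all $y$ that
\[
\tilde u(y)=u(x)+Du(x)\cdot(y-x)+o(|y-x|^2).
\]
So $\tilde u$ is differentiable, with $D\tilde u=Du$ on $\Omega$ and $D\tilde u=D\ell_E$ on $E$. The same reasoning gives $D\tilde u(y)=Du(x)+o(|y-x|)$. Thus $D^2\tilde u$ equals $D^2u$ on $\Omega$ and vanishes elsewhere, and it is continuous.

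The function $\tilde u$ satisfies $\kappa\in\partial\Gamma_2$ everywhere and is smooth where $D^2\tilde u\ne0$. Its gradient image is contained in that of $u$. By Theorem \ref{thm:E} or \ref{thm:M}, in the form noted after \eqref{eq:diff}, $\tilde u$ is a $2$-cylinder. Hence there is a unit vector $e$ such that $\Omega$ is a union of hyperplanes orthogonal to $e$, and $D^2u$ is a multiple of $e\otimes e$ on $\Omega$. Different components are disjoint, so they have the same $e$ up to sign. Therefore $D^2u$ is everywhere a multiple of $e\otimes e$, which is the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:T}}

\begin{proof}
Let $\Sigma_r(x)$ be the closed convex hull of the values of $Du$ in $B_r(x)$, and put $\Sigma(x)=\bigcap_{r>0}\Sigma_r(x)$. Take $x=0$ and $u(0)=0$. The functions $u_r(z)=u(rz)/r$ have gradients in $\Sigma_{2r}(0)$ on $B_2$. They satisfy \eqref{eq:visc} with the matrix $S(rz,p)$ and with $r\Lambda$ in place of $\Lambda$. This matrix satisfies \eqref{eq:SK} with a fixed $K$ and with $Cr$ in place of $\Lambda$.

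Let $U$ be a limit of $u_{r_j}$ with $r_j\to0$. Then $U\le h_{\Sigma(0)}$. Fix $q$, and let $\rho_j$ and $\rho_\infty$ be the maxima of $|p-q|$ over $\Sigma_{2r_j}(0)$ and $\Sigma(0)$. Then $\rho_\infty\le\rho_j\to\rho_\infty$. Suppose that $U(z)-q\cdot z\le\rho_\infty-3\delta$ on the unit sphere for some $\delta>0$. After enlarging $K$, Proposition \ref{prop:drop} applies to $u_{r_j}$ for large $j$. It gives $\rho_\infty\le\rho_j-\eta$ with $\eta$ independent of $j$, which is impossible.

So \eqref{eq:far} holds, and $U=h_{\Sigma(0)}$ on the sphere by Lemma \ref{lem:supp}. Since $U$ was arbitrary, this proves the expansion. If $\dim\Sigma(0)\ge m$, Lemma \ref{lem:cut} gives test functions touching $u_{r_j}$ from below with $\G\ge c_0K^{-2}>r_j\Lambda$. This contradicts \eqref{eq:visc}, so $\dim\Sigma(0)\le m-1$.

By the expansion, $u$ is differentiable at $x$ exactly when $\Sigma(x)$ is a point. In that case $\Sigma_r(x)$ shrinks to this point, which gives the continuity of $Du$.

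The covering is obtained as for convex functions \cite{AAC}. Suppose that $\dim\Sigma(x)\ge j$. Then there are rational numbers $\epsilon,r>0$, a vector $p_x$ and an orthogonal projection $\pi_x$ of rank $j$ such that
\[
u(x+z)-u(x)\ge p_x\cdot z+\epsilon|\pi_xz|-\epsilon|z|/8\qquad\text{for }|z|\le r .
\]
Divide these points into countably many sets of diameter at most $r$ as follows. On each set $\epsilon$ and $r$ are fixed, $|p_x-p_{x'}|\le\epsilon/4$, and $\|\pi_x-\pi\|\le1/4$ for one projection $\pi$ of rank $j$. For $x,x'$ in the same set, add the inequality at $x$ with $z=x'-x$ to the one at $x'$ with $z=x-x'$. The result is $|\pi(x'-x)|\le|x'-x|/2$. So each set lies in a Lipschitz graph over $\ker\pi$, which has dimension $n-j$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AAC} G. Alberti, L. Ambrosio, P. Cannarsa, On the singularities of convex functions, Manuscripta Math. 76 (1992).
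\bibitem{ACE} H. Alencar, M. do Carmo, M. F. Elbert, Stability of hypersurfaces with vanishing $r$-mean curvatures in Euclidean spaces, J. Reine Angew. Math. 554 (2003).
\bibitem{BDG} E. Bombieri, E. De Giorgi, E. Giusti, Minimal cones and the Bernstein problem, Invent. Math. 7 (1969).
\bibitem{BDM} E. Bombieri, E. De Giorgi, M. Miranda, Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche, Arch. Rational Mech. Anal. 32 (1969).
\bibitem{Caf} L. Caffarelli, A Harnack inequality approach to the regularity of free boundaries, Part I, Rev. Mat. Iberoamericana 3 (1987).
\bibitem{Cal} E. Calabi, Examples of Bernstein problems for some nonlinear equations, Proc. Sympos. Pure Math. 15 (1970).
\bibitem{CJZ} R. Chen, H. Jian, X. Zhou, An integral approach to prescribing scalar curvature equations, arXiv preprint (August 2024).
\bibitem{CZZ} R. Chen, X. Zhou, R. Zhu, Interior $C^{2,\alpha}$ regularity for the quadratic Hessian equation, arXiv:2608.29484.
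\bibitem{CY} S.-Y. Cheng, S.-T. Yau, Maximal space-like hypersurfaces in the Lorentz-Minkowski spaces, Ann. of Math. 104 (1976).
\bibitem{CW} K.-S. Chou, X.-J. Wang, A variational theory of the Hessian equation, Comm. Pure Appl. Math. 54 (2001).
\bibitem{CEG} M. Crandall, L. C. Evans, R. Gariepy, Optimal Lipschitz extensions and the infinity Laplacian, Calc. Var. Partial Differential Equations 13 (2001).
\bibitem{CIL} M. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{DGJ} S. Dinew, M. Guo, H. Jiao, Three Bernstein type theorems for hypersurfaces with zero Gaussian curvature, arXiv:2601.08124.
\bibitem{DK} S. Dinew, S. Ko\l odziej, Liouville and Calabi-Yau type theorems for complex Hessian equations, Amer. J. Math. 139 (2017).
\bibitem{GLN} M. Gonz\'alez, Y. Y. Li, L. Nguyen, Existence and uniqueness to a fully nonlinear version of the Loewner-Nirenberg problem, Commun. Math. Stat. 6 (2018).
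\bibitem{HN} P. Hartman, L. Nirenberg, On spherical image maps whose Jacobians do not change sign, Amer. J. Math. 81 (1959).
\bibitem{He} R. He, Gradient estimates for Hessian equations with measure data, arXiv:2610.38846.
\bibitem{HW} L.-H. Huang, D. Wu, Hypersurfaces with nonnegative scalar curvature, J. Differential Geom. 95 (2013).
\bibitem{HLT} J.-Y. Hung, J. Liu, N. Trudinger, A new approach to interior estimates for fully nonlinear elliptic equations, arXiv:2610.15457.
\bibitem{IL} H. Ishii, P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, J. Differential Equations 83 (1990).
\bibitem{Kor} N. Korevaar, A priori interior gradient bounds for solutions to elliptic Weingarten equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987).
\bibitem{LN} Y. Y. Li, L. Nguyen, Solutions to the $\sigma_k$-Loewner-Nirenberg problem on annuli are locally Lipschitz and not differentiable, J. Math. Study 54 (2021).
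\bibitem{LNX} Y. Y. Li, L. Nguyen, J. Xiong, Regularity of viscosity solutions of the $\sigma_k$-Loewner-Nirenberg problem, Proc. Lond. Math. Soc. 127 (2023).
\bibitem{LW} Z. Li, K. Wu, Interior Hessian estimates for the quadratic Hessian equation, arXiv:2608.23233.
\bibitem{Lyu} Y. Lyu, $C^{1,\alpha}$ and $W^{2,1+\varepsilon}$ regularity for the $2$-Hessian equation, arXiv:2610.35839.
\bibitem{Moo} C. Mooney, Strict $2$-convexity of convex solutions to the quadratic Hessian equation, Proc. Amer. Math. Soc. 149 (2021).
\bibitem{Mos} J. Moser, On Harnack's theorem for elliptic differential equations, Comm. Pure Appl. Math. 14 (1961).
\bibitem{QY} G. Qiu, J. Yan, Interior curvature estimates for the graphical scalar curvature equation in all dimensions, arXiv:2609.02581.
\bibitem{Sac} R. Sacksteder, On hypersurfaces with no negative sectional curvatures, Amer. J. Math. 82 (1960).
\bibitem{SN} G. Silva Neto, On stable hypersurfaces with vanishing scalar curvature, Math. Z. 277 (2014).
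\bibitem{Urb} J. Urbas, On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations, Indiana Univ. Math. J. 39 (1990).
\bibitem{Wang} X.-J. Wang, Interior gradient estimates for mean curvature equations, Math. Z. 228 (1998).
\bibitem{Zhou} J. Zhou, Total mean curvature gaps for scalar-flat hypersurfaces, arXiv:2610.24653.
\end{thebibliography}

\end{document}
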